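\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainpro}[mainthm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defis}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Higher rank symmetric spaces are not coarsely polyhedral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

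\maketitle

\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} We prove that a symmetric space of non-compact type with an irreducible factor of rank at least $2$ is not quasi-isometric to any CAT(0) Euclidean polyhedral complex with finitely many shapes. It does not even embed quasi-isometrically into such a complex of the same rank. No group action, local finiteness or geodesic completeness is assumed. This extends Haettel's answer to a question of Haglund from cubes to arbitrary cells. The obstruction is a continuous symmetry, which appears in a limit of every CAT(0) space quasi-isometric to the symmetric space.
\end{minipage}
\end{center}

\section*{Introduction}

A \emph{Euclidean complex} is obtained by gluing convex Euclidean polytopes along isometric faces, and it carries the induced length metric. Euclidean complexes and symmetric spaces are the two main sources of CAT(0) spaces (see~\cite{BH}), and it is a classical problem to decide when a symmetric space can be replaced by a complex. Every real hyperbolic manifold has a piecewise Euclidean metric of non-positive curvature (see~\cite{CDM}). A closed irreducible locally symmetric manifold of higher rank has none, by work of Leeb~\cite{Leeb} and of Davis, Okun and Zheng~\cite{DOZ}.

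Without a group action the problem is different. For instance, the last result applies to irreducible quotients of $\HH^2\times\HH^2$, whereas every product of rank one symmetric spaces is quasi-isometric to a CAT(0) cube complex (see~\cite{HaW}). These products are the symmetric spaces of \emph{spherical type $A_1^r$}. Answering a question of Haglund, Haettel showed that no other symmetric space of non-compact type is quasi-isometric to a CAT(0) cube complex (see~\cite{Hae}). His obstruction is that flats branch in too many directions. Such branching has since been studied by Munro and Petyt~\cite{MP} and by Bader, Bensaid and Petyt~\cite{BBP}.

This obstruction applies equally to affine buildings, which are CAT(0) Euclidean complexes. So it does not tell whether a higher rank symmetric space has a polyhedral model with cells other than cubes. We show here that it has none. Since asymptotic cones of symmetric spaces are affine buildings (see~\cite{KL}), we look for an obstruction at a fixed scale.

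\begin{defis}
A family $(c_s)_{s\in\R}$ of unit speed geodesic rays in a CAT(0) space is \emph{invariant} if
\begin{itemize}
\item the map $s\mapsto c_s(t)$ is continuous for each $t\geq 0$, and
\item the distance $d(c_s(t),c_{s'}(t'))$ depends only on $s'-s$, $t$ and $t'$.
\end{itemize}
It is \emph{horocyclic} if moreover there is $\kappa>0$ such that $d(c_0(t),c_s(t))\geq 1$ for all large $t$ and all $s\in[e^{-\kappa t},1]$.
\end{defis}

The model is the family $c_s(t)=s+ie^{-t}$ in the upper half-plane. A \emph{limit} of a CAT(0) space $Y$ is an ultralimit of a sequence $(Y,o_n)$, without rescaling. The \emph{rank} $\rk Y$ is the supremum of the topological dimensions of the compact subsets of the asymptotic cones of $Y$. It is a quasi-isometry invariant, and it is the usual rank for symmetric spaces.

\begin{mainthm}\label{thm:family}
Let $X$ be a symmetric space of non-compact type whose spherical type is not $A_1^r$, and let $k\geq 0$. Assume that $X\times\R^k$ embeds quasi-isometrically into a complete CAT(0) space $Y$ with $\rk Y\leq\rk X+k$. Then some limit of $Y$ contains a horocyclic family of rays.
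\end{mainthm}

A Euclidean simplicial complex has \emph{$M$-bounded shapes} if its dimension is at most $M$ and each simplex is the image of a regular simplex with unit edges under an affine $M$-biLipschitz map. It has \emph{bounded shapes} if this holds for some $M$. After subdivision, this covers all Euclidean complexes with finitely many isometry types of cells. We will see that limits of such complexes contain no horocyclic family, which gives our main result.

\begin{mainthm}\label{thm:embedding}
Let $X$ be a symmetric space of non-compact type whose spherical type is not $A_1^r$, and let $k\geq 0$. There is no quasi-isometric embedding of $X\times\R^k$ into a CAT(0) complex with bounded shapes of rank at most $\rk X+k$.
\end{mainthm}

The complex may have any finite dimension. It need not be locally finite or geodesically complete, and no group is assumed to act on it. Recall also that quasi-isometric embeddings in equal rank are not rigid in general, even between symmetric spaces (see~\cite{FW}).

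\medskip

We obtain the list of the symmetric spaces which have a polyhedral model.

\begin{mainthm}\label{thm:classification}
For a symmetric space $X$ of non-compact type, the following are equivalent.
\begin{itemize}
\item $X$ is quasi-isometric to a CAT(0) complex with bounded shapes.
\item $X$ is quasi-isometric to a finite-dimensional CAT(0) cube complex.
\item Every irreducible factor of $X$ has rank $1$.
\end{itemize}
\end{mainthm}

The obstruction is already present in large balls.

\begin{mainthm}\label{thm:balls}
Let $X$ be a symmetric space of non-compact type whose spherical type is not $A_1^r$. For all $L,M\geq 1$ there is $R$ such that no ball of radius at least $R$ in $X$ is $L$-quasi-isometric to a CAT(0) complex with $M$-bounded shapes.
\end{mainthm}

For lattices, the existence of a polyhedral model depends on the ground field, in contrast with the existence of a cubical one.

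\begin{mainthm}\label{thm:lattices}
Let $\Gamma$ be a uniform lattice in a finite product $\prod_i\mathbf{G}_i(\K_i)$, where $\mathbf{G}_i$ is a simple algebraic group over a local field $\K_i$. Then $\Gamma$ is quasi-isometric to a CAT(0) complex with bounded shapes if and only if $\mathbf{G}_i$ has $\K_i$-rank at most $1$ whenever $\K_i$ is archimedean.
\end{mainthm}

We do not know whether the bound on the rank can be removed from Theorem~\ref{thm:embedding}, or the bound on the shapes from Theorem~\ref{thm:classification}.

\medskip

The horocyclic family comes from holonomy between parallel sets, an idea due to Leeb~\cite{Leeb}. In his setting the Tits boundary is a building, geodesics extend, and holonomy maps are isometries. None of this is available here. We use the amenability of a minimal parabolic subgroup to straighten a countable family of flats, indexed by a discrete Heisenberg group. The commutator relation then gives a $1$-Lipschitz holonomy map, whose iterates become isometric in a limit. Two steps of the argument may be useful elsewhere. The first one produces the flats.

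\begin{mainpro}\label{pro:flat}
Let $Y$ be a complete CAT(0) space of rank at most $r$, let $Y^\omega$ be its ultrapower, and let $L\geq 1$. There is $D$ with the following property. Let $\varphi:\R^r\to Y$ be an $L$-quasi-isometric embedding. Assume that there are a norm $\|\cdot\|$ and a sequence $\lambda_n\to+\infty$ such that $d(\varphi(\lambda_na),\varphi(\lambda_nb))/\lambda_n\to\|a-b\|$ for all $a,b\in\R^r$. Then the norm is Euclidean, and there is an isometric embedding $E:(\R^r,\|\cdot\|)\to Y^\omega$ such that
$$\lim_\omega \frac{d(E(\lambda_na),\varphi(\lambda_na))}{\lambda_n}=0\quad\text{for all }a\in\R^r.$$
Moreover, $E(\R^r)$ and all the flats parallel to it are at Hausdorff distance less than $D$ from $\varphi(\R^r)$.
\end{mainpro}

For proper spaces, closely related results are due to Lang and Schroeder~\cite{LS}, Kleiner and Lang~\cite{KLa}, and Huang, Kleiner and Stadler~\cite[Theorem~7.4]{HKS}. Our proof does not need properness, and it uses barycenters as in Kleiner's work~\cite{Kle}. The second step is in the spirit of Bridson's theorem that polyhedral isometries are semisimple (see~\cite{Bri}), although it involves no isometry of the ambient space.

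\begin{mainpro}\label{pro:linear}
Let $(c_s)$ be an invariant family of rays in a polyhedral CAT(0) space (see Definition~\ref{def:polyhedral}). There is $C$ such that $d(c_0(t),c_s(t))\leq C(1+t)|s|$ for all $s\in\R$ and $t\geq0$. In particular, the family is not horocyclic.
\end{mainpro}

\textbf{Organization of the paper:} Section~\ref{sec:polyhedral} introduces polyhedral spaces. Section~\ref{sec:ultralimits} deals with ultralimits, and reduces Theorem~\ref{thm:embedding} to Theorem~\ref{thm:family} and Proposition~\ref{pro:linear}. Proposition~\ref{pro:flat} is proved in Section~\ref{sec:flats}, Theorem~\ref{thm:family} in Section~\ref{sec:holonomy} and Proposition~\ref{pro:linear} in Section~\ref{sec:families}. Theorems~\ref{thm:classification}, \ref{thm:balls} and~\ref{thm:lattices} are derived in Section~\ref{sec:consequences}.

\section{Polyhedral spaces}\label{sec:polyhedral}

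All CAT(0) spaces are assumed to be complete, and we use~\cite{BH} for their basic properties. A map $f$ is an \emph{$L$-quasi-isometric embedding} if
$$L^{-1}d(p,q)-L\leq d(f(p),f(q))\leq Ld(p,q)+L$$
for all $p,q$. It is an \emph{$L$-quasi-isometry} if in addition its image is $L$-dense. In a simplicial complex, the \emph{carrier} of a point is the smallest closed simplex containing it.

\begin{defi}\label{def:polyhedral}
A CAT(0) space is \emph{polyhedral} if it is the underlying set of a finite-dimensional simplicial complex such that:
\begin{itemize}
\item[(P1)] each closed simplex, with the restricted distance, is affinely isometric to a Euclidean simplex;
\item[(P2)] for each point $p$, the carrier of every point close enough to $p$ contains $p$.
\end{itemize}
\end{defi}

By (P1) and the uniqueness of geodesics, closed simplices are convex.

\begin{lem}\label{lem:complex}
A CAT(0) complex with $M$-bounded shapes is polyhedral. Its barycentric coordinates are Lipschitz functions, with a constant depending only on $M$.
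\end{lem}

\begin{proof}
Barycentric coordinates are uniformly Lipschitz on each simplex, hence for the length metric. This implies (P2). Let $p$ be an interior point of a simplex $\sigma$. By (P2), short paths starting near $p$ stay in the union of the simplices containing $\sigma$. On this union, the orthogonal projections onto the affine span of $\sigma$ fit together into a map which does not increase lengths. So straight segments in the interior of $\sigma$ are local geodesics. In a CAT(0) space they are geodesics, and (P1) follows.
\end{proof}

We will also need the following standard fact.

\begin{lem}\label{lem:projection}
Let $C$ be a closed convex subset of a CAT(0) space, and let $F$ be a flat contained in a bounded neighbourhood of $C$. The nearest point projection $\pi$ onto $C$ is isometric on $F$.
\end{lem}

\begin{proof}
The function $d(\cdot,C)$ is convex and bounded on $F$, hence constant, and we may assume that it is positive. Then each $p\in F$ is the point of $F$ nearest to $\pi(p)$. For distinct $p,q\in F$, the four angles of the quadrilateral $p,q,\pi(q),\pi(p)$ are therefore at least $\pi/2$. By~\cite[Theorem~II.2.11]{BH} it is a flat rectangle.
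\end{proof}

\section{Ultralimits of spaces and complexes}\label{sec:ultralimits}

Ultralimits are taken along non-principal ultrafilters on countable sets, and we fix one such ultrafilter $\omega$ on $\mathbb{N}$. Asymptotic cones may have moving base points. The ultrapower $Y^\omega$ is the limit of $Y$ with a constant base point, and it contains $Y$.

An ultralimit of ultralimits is an ultralimit, along the sum of the ultrafilters. Hence a limit of a limit of $Y$ is a limit of $Y$, and a limit of $Y$ has rank at most $\rk Y$. Our definition of the rank agrees with the usual one by work of Kleiner.

\begin{thm}[{\cite[Theorems~A and~C]{Kle}}]\label{thm:kleiner}
The rank of a proper CAT(0) space with cocompact isometry group is the largest dimension of a flat in it.
\end{thm}

\begin{lem}\label{lem:ultralimit}
An ultralimit $Z=\lim(Y_n,o_n)$ of CAT(0) complexes with $M$-bounded shapes is polyhedral.
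\end{lem}

\begin{proof}
Define a vertex (respectively a simplex) of $Z$ to be the ultralimit of a sequence of vertices (respectively closed simplices) at bounded distance from $o_n$. By Lemma~\ref{lem:complex}, each simplex of $Z$ is isometric to a non-degenerate Euclidean simplex of dimension at most $M$. Its faces are simplices of $Z$, and the simplices cover $Z$. Distinct vertices of $Y_n$ are uniformly separated, so two sequences of vertices with the same limit agree almost everywhere. In particular, a simplex of $Z$ is determined by its vertices.

For a vertex $v=\lim v_n$, the barycentric coordinates of the $v_n$ converge to a Lipschitz function $t_v$ on $Z$. On a simplex of $Z$, it is the barycentric coordinate of $v$ if $v$ is one of the vertices, and it vanishes otherwise. So each $p\in Z$ is interior to exactly one simplex, whose vertex set is $\{v: t_v(p)>0\}$. This makes $Z$ a simplicial complex satisfying (P1), and (P2) follows from the continuity of the $t_v$.
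\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embedding}, assuming Theorem~\ref{thm:family} and Proposition~\ref{pro:linear}]
If there were such an embedding, some limit of the complex would contain a horocyclic family by Theorem~\ref{thm:family}. This limit is polyhedral by Lemma~\ref{lem:ultralimit}, which contradicts Proposition~\ref{pro:linear}.
\end{proof}

\section{Existence of flats}\label{sec:flats}

This section contains the proof of Proposition~\ref{pro:flat}, which is the only place where the rank is used. Fix $L\geq1$ and a CAT(0) space $Z$ of rank at most $r$. A \emph{quasiflat} will be the image of an $L$-quasi-isometric embedding $\R^r\to Z$.

Let $B_\rho$ be the closed ball of radius $\rho$ about $0$ in an $r$-dimensional Euclidean space. A map $c:B_\rho\to Z$ is \emph{$\eps$-flat} if $\big|d(c(a),c(b))-\|a-b\|\big|\leq\eps\rho$ for all $a,b\in B_\rho$. It is \emph{$\eps$-flat at all scales} if its restriction to $B_{\rho'}$ is $\eps$-flat for every $\rho'\leq\rho$.

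\begin{lem}\label{lem:improve}
There are $\delta,\eps_*\in(0,1)$ and $\rho_*>0$ with the following property. Let $Q$ be a quasiflat, let $\rho\geq\rho_*$, and let $c:B_\rho\to Z$ be $\eps_*$-flat. If $d(c(\cdot),Q)\leq\delta\rho$ on $B_\rho$, then $d(c(\cdot),Q)\leq\delta\rho/8$ on $B_{\rho/2}$.
\end{lem}

\begin{proof}
Let $\delta=\frac14(1+\sqrt rL^2)^{-1}$, and assume that no $\eps_*$ and $\rho_*$ work. Rescaling counterexamples, we find in an asymptotic cone $Z_\infty$ of $Z$ the following:
\begin{itemize}
\item the image $Q_\infty$ of an $L$-biLipschitz embedding of $\R^r$;
\item an isometric copy of $B_1$, contained in the closed $\delta$-neighbourhood of $Q_\infty$;
\item a point $p\in B_{1/2}\setminus Q_\infty$.
\end{itemize}
Extending the coordinate functions of $Q_\infty$, we get a $\sqrt rL^2$-Lipschitz retraction $\pi:Z_\infty\to Q_\infty$. It moves the points of $B_1$ by at most $1/4$. Let $g:B_1\times[0,1]\to Z_\infty$ be the geodesic homotopy from the inclusion to $\pi$, and let $K$ be its image. The compact set
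$$K_0=g(\partial B_1\times[0,1])\cup g(B_1\times\{1\})$$
does not contain $p$. Choose a small open ball $O$ about $p$ in $B_1$ whose closure misses $K_0$. Collapsing the complement of $O$ to a point $*$ defines a continuous map $q:B_1\cup K_0\to\mathbb{S}^r$. Since $K$ is compact, it has dimension at most $r$, so $q$ extends to $K$ by~\cite[Theorem~VI.4]{HW}. Then $q\circ g$ is a homotopy of maps $(B_1,\partial B_1)\to(\mathbb{S}^r,*)$ from a map of degree $\pm1$ to a constant map. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:scales}
Let $Q$ be a quasiflat, let $R\geq2\rho_*$, and let $c:B_R\to Z$ be $\eps_*$-flat at all scales, with $d(c(\cdot),Q)\leq\delta R$. Then
$$d(c(a),Q)\leq\frac\delta2\max(\|a\|,\rho_*)\quad\text{for all }a\in B_{R/2}.$$
\end{cor}

\begin{proof}
By induction, Lemma~\ref{lem:improve} applies at each radius $\rho=2^{-j}R\geq\rho_*$. Use the one for which $\rho/4<\max(\|a\|,\rho_*)\leq\rho/2$.
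\end{proof}

\begin{cor}\label{cor:uniform}
There is $D$, depending only on $Z$, $r$ and $L$, with the following property. Let $Q$ be a quasiflat, and let $E$ be an isometric embedding of an $r$-dimensional Euclidean space into $Z$. If $d(E(a),Q)-\delta\|a\|/2$ is bounded above, then the image of $E$ is at Hausdorff distance less than $D$ from $Q$.
\end{cor}

\begin{proof}
Corollary~\ref{cor:scales} applies to large enough balls about any point, so $d(E(a),Q)<\rho_*$ for all $a$. This yields a quasi-isometric embedding $\R^r\to\R^r$ with controlled constants. Such a map has coarsely dense image, with a controlled constant: otherwise a rescaled limit would be a non-surjective biLipschitz embedding $\R^r\to\R^r$, contradicting invariance of domain.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:flat}]
We use the constants associated to $Z=Y^\omega$, and we write $Q=\varphi(\R^r)$. All limits are taken along $\omega$. The map $\varphi_\infty(a)=\lim\varphi(\lambda_na)$ embeds $(\R^r,\|\cdot\|)$ isometrically into the CAT(0) space $Y_\infty=\lim(Y,d/\lambda_n,\varphi(0))$. So the norm is Euclidean, and we use it from now on.

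Fix $\eps\in(0,\eps_*]$. Choose a finite symmetric set of unit vectors $(x_i)$ which is $\eps/10$-dense in the unit sphere. Choose $\eta\in(0,\eps/20)$ so small that there are continuous positive functions $w_i$ on $B_\eta$ with
$$\sum_iw_i(a)=1\quad\text{and}\quad\sum_iw_i(a)x_i=a.$$
Let $p_{i,n}=\varphi(\lambda_nx_i)$, and let $m_n(a)\in Y$ be the point minimizing $\sum_iw_i(a)d(\cdot,p_{i,n})^2$. It depends continuously on $a$.

\medskip

We first show that $m_n(a)$ is close to $Q$. Let $(a_n)$ be any sequence in $B_\eta$, with limit $a$. The limit of $m_n(a_n)$ in $Y_\infty$ minimizes $\sum_iw_i(a)d(\cdot,\varphi_\infty(x_i))^2$, so it equals $\varphi_\infty(a)$. Let $v_i=(x_i-a)/\|x_i-a\|$. The comparison angle at $m_n(a_n)$ between $p_{i,n}$ and $p_{j,n}$ tends to $\angle(v_i,v_j)$. So the Alexandrov angle tends to some $\theta_{ij}\leq\angle(v_i,v_j)$. The first variation formula at the minimum, in the direction of $p_{j,n}$, gives in the limit
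$$\sum_iw_i(a)\|x_i-a\|\cos\theta_{ij}\leq0=\sum_iw_i(a)\|x_i-a\|\cos\angle(v_i,v_j).$$
All the weights are positive, so $\theta_{ij}=\angle(v_i,v_j)$ for all $i$ and $j$.

The vectors $v_i$ are $\eps/5$-dense in the unit sphere. For each unit vector $v$, choose $i(v)$ with $\|v-v_{i(v)}\|\leq\eps/5$. For $t\leq\lambda_n/2$, let $c_n(tv)$ be the point at distance $t$ from $m_n(a_n)$ on the segment towards $p_{i(v),n}$. Distances between points of two such segments lie between the Euclidean values given by the Alexandrov angle and by the comparison angle. Hence $c_n:B_{\lambda_n/2}\to Y$ is $\eps$-flat at all scales for almost every $n$. Its image lies within $o(\lambda_n)$ of $Q$, because $\varphi_\infty(\R^r)$ is convex. So Corollary~\ref{cor:scales} applies to $c_n$, and in particular $d(m_n(a_n),Q)<\rho_*$. Since $(a_n)$ was arbitrary, for almost every $n$ we have $d(m_n(\cdot),Q)<\rho_*$ on all of $B_\eta$.

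\medskip

Next we choose $a_n$. The restriction of $\varphi$ to a sufficiently separated net is biLipschitz. Extending its inverse, we get a Lipschitz map $\psi:Y\to\R^r$ such that $\psi\circ\varphi$ is at bounded distance from the identity. The continuous maps $a\mapsto\psi(m_n(a))/\lambda_n$ converge to the identity, uniformly on $B_\eta$. By Brouwer's theorem, for almost every $n$ there is $a_n$ with $\psi(m_n(a_n))=0$. As $m_n(a_n)$ is within $\rho_*$ of $Q$, its distance to $\varphi(0)$ is bounded by a constant $D'$ independent of $n$ and $\eps$.

Now let $\eps$ tend to $0$. We obtain maps $c^j:B_{R_j}\to Y$, with $R_j\to+\infty$, which are $1/j$-flat at all scales, satisfy the conclusion of Corollary~\ref{cor:scales}, and send $0$ within $D'$ of $\varphi(0)$. Their ultralimit is an isometric embedding $E:\R^r\to Y^\omega$. Since the ultrapower of $Q$ lies within $L$ of $Q$, Corollary~\ref{cor:uniform} applies to $E$ and to every parallel flat.

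Finally, in the cone $\lim(Y^\omega,d/\lambda_n,\varphi(0))$, the maps induced by $E$ and $\varphi$ are isometric embeddings with the same image and the same origin. After precomposing $E$ with a linear isometry, they are equal.
\end{proof}

\section{Proof of Theorem~\ref{thm:family}}\label{sec:holonomy}

Let $r=\rk X+k$. By the Iwasawa decomposition, we identify $X\times\R^k$ with a solvable group $S=N\rtimes\fa$ with a left invariant metric, where $\fa\simeq\R^r$. We write $e^a$ for the element of $S$ given by $a\in\fa$. For $u\in N$, the map $a\mapsto ue^a$ parametrizes a maximal flat $F_u$. Let $f:S\to Y$ be an $L$-quasi-isometric embedding.

Let $\gamma$ be the highest restricted root of an irreducible factor of $X$ of rank at least $2$. By irreducibility, there is a positive root $\alpha$, not proportional to $\gamma$, whose scalar product with $\gamma$ is positive. Then $\beta=\gamma-\alpha$ is a positive root. By the representation theory of $\mathfrak{sl}_2$, there are $U_\alpha\in\fg_\alpha$ and $U_\beta\in\fg_\beta$ such that $U_\gamma=[U_\alpha,U_\beta]$ is non-zero. The root space $\fg_\gamma$ is central in the Lie algebra of $N$. So the elements
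$$x=\exp U_\alpha,\qquad y=\exp U_\beta,\qquad z=xyx^{-1}y^{-1}=\exp U_\gamma$$
generate a discrete Heisenberg group $H$. We fix $v_0\in\fa$ with $\alpha(v_0)=1$ and $\beta(v_0)=-1$, so that $\gamma(v_0)=0$.

We need two estimates in $S$. If $\chi$ is a positive root and $U\in\fg_\chi$, then
\begin{equation}\label{eq:contract}
d(ue^a,u\exp(U)e^a)=d(1,\exp(e^{-\chi(a)}U))\leq e^{-\chi(a)}|U|.
\end{equation}
In the other direction, there is $c>0$ such that for all $a\in\fa$ and $j\geq1$,
\begin{equation}\label{eq:expand}
d(e^a,F_{z^j})\geq c(\log j-\gamma(a))-1/c.
\end{equation}
Indeed, the projection $S\to\fa$ is $1$-Lipschitz, so $d(e^a,z^je^a)\leq2d(e^a,F_{z^j})$. The left-hand side equals $d(1,\exp(je^{-\gamma(a)}U_\gamma))$, and $t\mapsto\exp(tU_\gamma)$ is a horocycle in a totally geodesic hyperbolic plane.

\medskip

We begin by improving $f$, using an invariant measure on the closure of its translates. This use of amenability goes back to Shalom~\cite{Sha}.

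\begin{lem}\label{lem:ergodic}
After replacing $Y$ by a limit, and $f$ by another $L$-quasi-isometric embedding, there are a norm $\|\cdot\|$ on $\fa$ and a sequence $\lambda_n\to+\infty$ such that
$$\frac{d(f(ue^{\lambda_na}),f(ue^{\lambda_nb}))}{\lambda_n}\longrightarrow\|a-b\|\quad\text{for all }u\in H\text{ and }a,b\in\fa.$$
\end{lem}

\begin{proof}
Let $\fa_\Z$ be a lattice in $\fa$, with rational span $\fa_\Q$. Let $\Lambda<S$ be the countable solvable group generated by $H$ and $\fa_\Z$. For $g\in\Lambda$, consider the pseudometric $\Theta_g(p,q)=d(f(gp),f(gq))$ on $\Lambda$. The closure $\Omega$ of these pseudometrics for pointwise convergence is compact and metrizable. The group $\Lambda$ acts on $\Omega$ by $(\Theta\cdot g)(p,q)=\Theta(gp,gq)$. Being amenable, it preserves a probability measure.

For $a\in\fa_\Z$, Kingman's subadditive ergodic theorem~\cite{Kin} shows that $\Theta(1,e^{na})/n$ converges almost surely and in $L^1$ to some $\ell_\Theta(a)$. By the triangle inequality, $\ell_{\Theta\cdot e^b}=\ell_\Theta$ for $b\in\fa_\Z$. Extend $\ell_\Theta$ to $\fa_\Q$ by homogeneity. Let $u\in H$ and $a,b\in\fa_\Q$, and let $n$ tend to infinity along the factorials. By invariance of the measure,
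$$\Big\|\frac{\Theta(ue^{nb},ue^{na})}n-\ell_{\Theta\cdot u}(a-b)\Big\|_{L^1}=\Big\|\frac{\Theta(1,e^{n(a-b)})}n-\ell_\Theta(a-b)\Big\|_{L^1}\longrightarrow0.$$
Along some subsequence $(\lambda_n)$, the convergence holds almost surely for all of the countably many triples $(u,a,b)$. Fix $\Theta=\lim\Theta_{g_i}$ for which it holds. Replace $Y$ by $\lim_\omega(Y,f(g_i))$ and $f$ by $\lim_\omega f(g_i\,\cdot)$.

Since $f$ is a quasi-isometric embedding, the limit in the statement now exists for all $a,b\in\fa$. It is a homogeneous translation invariant metric, so it is given by a norm $\|\cdot\|_u$. If $a$ lies in the cone $\{\alpha\geq0,\beta\geq0\}$, then $d(ue^{\lambda_na},e^{\lambda_na})$ is bounded by~\eqref{eq:contract}. Every vector is a difference of two vectors of this cone, so $\|\cdot\|_u$ does not depend on $u$.
\end{proof}

Apply Proposition~\ref{pro:flat} to the maps $a\mapsto f(ue^a)$, and replace $Y$ by $Y^\omega$. We endow $\fa$ with the Euclidean norm $\|\cdot\|$ and its scalar product. We obtain a constant $D$ and isometric embeddings $E_u:\fa\to Y$, for $u\in H$.

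\begin{lem}\label{lem:monotone}
Let $u,u'\in H$, and let $E,E':\fa\to Y$ be isometric embeddings at bounded distance from $E_u,E_{u'}$ respectively. For all $a,b\in\fa$, the function $t\mapsto d(E(a+tv),E'(b+tv))$ is non-increasing on $\R$ in each of the following cases:
\begin{itemize}
\item $\alpha(v)\geq0$ and $\beta(v)\geq0$;
\item $u'\in u\langle x\rangle$ and $\alpha(v)\geq0$;
\item $u'\in u\langle y\rangle$ and $\beta(v)\geq0$;
\item $u'\in u\langle z\rangle$ and $\gamma(v)\geq0$.
\end{itemize}
\end{lem}

\begin{proof}
In each case $d(ue^{tv},u'e^{tv})$ is bounded for $t\geq0$, by~\eqref{eq:contract}. So the value of the function at $\lambda_n$, divided by $\lambda_n$, tends to $0$ along $\omega$. A convex function with this property is non-increasing.
\end{proof}

We now synchronize the parametrizations. Choose a basis $v_1,\dots,v_r$ of $\fa$ made of unit vectors on which $\alpha$ and $\beta$ are positive. By Lemma~\ref{lem:monotone}, the endpoint $\xi_i$ of the ray $t\mapsto E_u(tv_i)$ does not depend on $u$. Let $b_i$ be a Busemann function at $\xi_i$, and define a Lipschitz map $B:Y\to\fa$ by $\langle B(p),v_i\rangle=-b_i(p)$. If an isometric embedding $E$ is at bounded distance from some $E_u$, then $B\circ E$ is a translation. After precomposing each $E_u$ with a translation, we may assume that $B\circ E_u$ is the identity.

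Let $\cF_u$ be the set of isometric embeddings $E:\fa\to Y$ which are at bounded distance from $E_u$ and such that $B\circ E$ is the identity. Their images are at Hausdorff distance less than $D$ from $f(F_u)$. For any $E\in\cF_u$ and $E'\in\cF_{u'}$, we have
\begin{equation}\label{eq:sync}
d(E(a),E'(a))\leq(1+\operatorname{Lip}B)\,d(E(a),E'(\fa)).
\end{equation}
In particular, two elements of the same $\cF_u$ are at distance at most $C_0=2D(1+\operatorname{Lip}B)$.

Let $P_u$ be the union of the lines parallel to $t\mapsto E_u(tv_0)$. It is closed and convex, and it contains the images of all the elements of $\cF_u$. Since $\gamma(v_0)=0$, Lemma~\ref{lem:monotone} shows that $P_{uz^j}=P_u$ for all $j\in\Z$.

\begin{lem}\label{lem:transport}
Let $u\in H$, and let $u'$ be one of $ux^{\pm1}$, $uy^{\pm1}$. There is a $1$-Lipschitz map $\tau:P_u\to P_{u'}$ such that $\tau\circ E\in\cF_{u'z^j}$ for all $j\in\Z$ and $E\in\cF_{uz^j}$.
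\end{lem}

\begin{proof}
We treat $u'=ux^{\pm1}$. For the other case, replace $\alpha$ by $\beta$ and $v_0$ by $-v_0$. The rays $E_u(tv_0)$ and $E_{u'}(tv_0)$, $t\geq0$, have the same endpoint $\xi$. For $p\in Y$, let $p_n$ be the point at distance $n$ from $p$ on the ray towards $\xi$. Fix $o\in Y$, and define
$$\iota:Y\to\lim_\omega(Y,o_n),\qquad\iota(p)=\lim_\omega p_n.$$
This map is $1$-Lipschitz. It is isometric on each of $P_u$ and $P_{u'}$, where $p\mapsto p_n$ is a translation. Let $\pi$ be the projection onto the closed convex set $\iota(P_{u'})$, and define $\tau:P_u\to P_{u'}$ by $\iota\circ\tau=\pi\circ\iota$. It is $1$-Lipschitz.

Let $E\in\cF_{uz^j}$ and $E'=\tau\circ E$. Given $a\in\fa$, we have $\alpha(a+tv_0)\geq0$ for large $t$. So Lemma~\ref{lem:monotone}, applied in the direction $a+tv_0$, gives
$$d(\iota E(a),\iota E_{u'z^j}(a))\leq d(E(0),E_{u'z^j}(0)).$$
By Lemma~\ref{lem:projection}, $E'$ is an isometric embedding. As $\pi$ fixes $\iota E_{u'z^j}(a)$, the map $E'$ is at bounded distance from $E_{u'z^j}$.

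It remains to see that $B(E'(0))=0$. Applying $\pi\circ\iota$, we get $d(E(a),E'(b))\geq\|a-b\|$ for all $a,b$. In particular $d(E'(0),E(tv_i))\geq t$, and so $b_i(E'(0))\geq b_i(E(0))$. Similarly $d(E(0),E'(tv_i))\geq t$, which gives the reverse inequality.
\end{proof}

Write $P=P_1=P_z$. Composing four of these maps, we obtain the holonomy
$$h:P=P_1\longrightarrow P_x\longrightarrow P_{xy}\longrightarrow P_{xyx^{-1}}\longrightarrow P_z=P.$$
It is $1$-Lipschitz, and it sends $\cF_{z^j}$ into $\cF_{z^{j+1}}$ for every $j$. Following the loop backwards, we also obtain a $1$-Lipschitz map $h':P\to P$ which sends $\cF_{z^{j+1}}$ into $\cF_{z^j}$. These maps need not be inverse to each other, but $h'$ prevents the iterates of $h$ from collapsing the flats.

\begin{lem}\label{lem:rays}
There is $C\geq1$ such that, for each $n\geq1$, there are geodesic rays $(\ell_i)_{i\geq0}$ in $P$ with $h\circ\ell_i=\ell_{i+1}$ and the following properties. For all $i\geq0$ and $1\leq j\leq n$,
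\begin{align}
d(\ell_i(t),\ell_{i+j}(t))&\leq C&&\text{if }0\leq t\leq C^{-1}\log(n/j),\label{eq:upper}\\
d(\ell_i(t),\ell_{i+j}(t))&\geq t/C-\log(n/j)-C&&\text{for all }t\geq0.\label{eq:lower}
\end{align}
\end{lem}

\begin{proof}
Let $\Phi_i=h^i\circ E_1\in\cF_{z^i}$, and let $\Delta_j(a)=d(\Phi_0(a),\Phi_j(a))$. The maps $(h')^i\circ\Phi_i$ and $(h')^i\circ\Phi_{i+j}$ are within $C_0$ of $\Phi_0$ and $\Phi_j$ respectively. Hence
\begin{equation}\label{eq:uniform}
\Delta_j(a)-2C_0\leq d(\Phi_i(a),\Phi_{i+j}(a))\leq\Delta_j(a).
\end{equation}

Call a pair $(a,b)\in\fa^2$ \emph{matched} if $d(\Phi_0(a),f(e^b))\leq D$. Every $a$, and every $b$, belongs to a matched pair. By~\eqref{eq:contract}, \eqref{eq:expand} and~\eqref{eq:sync}, there is $C_1\geq1$ such that for every matched pair and every $j\geq1$,
\begin{equation}\label{eq:matched}
\Delta_j(a)\leq C_1\ \text{ if }\gamma(b)\geq\log j,\qquad\text{and}\qquad\Delta_j(a)\geq\frac{\log j-\gamma(b)}{C_1}-C_1.
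\end{equation}

Let $w\in\fa$ be the unit vector such that $\gamma$ is a positive multiple of $\langle\cdot,w\rangle$. By the last case of Lemma~\ref{lem:monotone}, $\Delta_j(a)$ is a non-increasing function of $\langle a,w\rangle$. By~\eqref{eq:matched}, there is a smallest $T\in\R$ such that $\Delta_j(Tw)\leq C_1$ for all $j\leq n$. For $t\geq0$, let $a_t=(T-t)w$ and $\ell_i(t)=\Phi_i(a_t)$. Choose a matched pair $(a_t,b_t)$, and let $\mu_t=\max(0,\log n-\gamma(b_t))$. We claim that
\begin{equation}\label{eq:depth}
t/C_2-1\leq\mu_t\leq C_2(t+1),
\end{equation}
for some $C_2\geq1$ independent of $n$ and $t$.

Since $\Delta_n(a_0)\leq C_1$, we have $\mu_0\leq2C_1^2$ by~\eqref{eq:matched}. Moreover $\|b_t-b_0\|=O(t+1)$, because $f$ is a quasi-isometric embedding. This proves the upper bound. For the lower bound, choose $b$ with $\gamma(b)\geq\log n$ and $\|b-b_t\|=O(\mu_t)$, and choose a matched pair $(a,b)$. Then $\Delta_j(a)\leq C_1$ for all $j\leq n$, so $\langle a,w\rangle\geq T$. Therefore $t\leq\|a-a_t\|=O(\mu_t+1)$, which proves~\eqref{eq:depth}.

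If $1\leq t\leq C_2^{-1}\log(n/j)$, then $\gamma(b_{t-1})\geq\log j$ by~\eqref{eq:depth}, so $\Delta_j(a_t)\leq C_1+2$. The same bound holds for $t\leq1$ by the definition of $T$. On the other hand, \eqref{eq:matched} and~\eqref{eq:depth} give
$$\Delta_j(a_t)\geq\frac{t}{C_1C_2}-\log(n/j)-C_1-1,$$
the right-hand side being negative if $\mu_t=0$. We conclude using~\eqref{eq:uniform}.
\end{proof}

We can now build the horocyclic family. Fix $n$, and consider the rays $\ell_i$ given by Lemma~\ref{lem:rays}.

\medskip

\emph{A point which moves little.} Let $p=\ell_0(0)$, so that $d(p,h^jp)\leq C$ for $j\leq n$. Consider the map sending $q\in P$ to the point of $[hq,p]$ at distance $d(hq,p)/n$ from $hq$. It is $(1-1/n)$-Lipschitz, so it has a fixed point $m\in P$. By convexity, for $1\leq j\leq n$,
$$d(m,h^jp)\leq(1-1/n)\,d(m,h^{j-1}p)+C/n.$$
Hence $d(m,h^np)\leq d(m,p)/2+C$. Since $d(m,p)\leq d(m,h^np)+C$, we obtain
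$$d(m,p)\leq4C\qquad\text{and}\qquad d(m,hm)=d(hm,p)/n\leq5C/n.$$

\emph{Almost invariant rays.} Let $\mathsf{b}_i$ be the Busemann function of $\ell_i$ vanishing at $\ell_i(0)$. We have $\mathsf{b}_{i+1}\circ h\leq\mathsf{b}_i$ on $P$. So the sequence $\mathsf{b}_i(h^im)$ is non-increasing, and it is bounded below by $-4C$. Choose $i_0$ such that $\mathsf{b}_{i_0}(h^{i_0}m)$ is within $1/n$ of the limit. Let $\sigma_{i_0}$ be the ray in $P$ from $h^{i_0}m$ asymptotic to $\ell_{i_0}$, and let $\sigma_i=h^{i-i_0}\circ\sigma_{i_0}$ for $i\geq i_0$. Each $\sigma_i$ is $1$-Lipschitz, and $\mathsf{b}_i(\sigma_i(0))-\mathsf{b}_i(\sigma_i(t))\geq t-1/n$. So $\sigma_i$ is a geodesic ray up to an additive error $1/n$. We also have
\begin{equation}\label{eq:close}
d(\sigma_i(t),\ell_i(t))\leq4C\qquad\text{and}\qquad d(\sigma_i(0),\sigma_{i+1}(0))\leq5C/n.
\end{equation}
The distance $d(\sigma_i(t),\sigma_{i+j}(t'))$ is non-increasing in $i$, and it is $1$-Lipschitz in $t$ and in $t'$. Let $d_n(j,t,t')$ be its limit. Choose $i_n\geq i_0+n^2$ such that the distance is within $1/n$ of this limit whenever $i\geq i_n-n^2$, $0\leq j\leq n^2$ and $t,t'\leq n$.

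\medskip

\emph{The limit.} We now write $\sigma_i^n$ for $\sigma_i$ and let $n$ vary. In the limit $Z=\lim_\omega(Y,\sigma^n_{i_n}(0))$, each sequence of integers $(j_n)$ with $j_n/n$ bounded defines a geodesic ray $\lim_\omega\sigma^n_{i_n+j_n}$. Consider two such rays $c,c'$, and assume that $s=\lim_\omega|j_n-j'_n|/n$ is less than $1$. By~\eqref{eq:upper} and~\eqref{eq:close}, we have $d(c(0),c'(0))\leq5Cs$, and $d(c(t),c'(t))\leq9C$ for $t<C^{-1}\log(1/s)$. By convexity, for these values of $t$,
\begin{equation}\label{eq:modulus}
d(c(t),c'(t))\leq5Cs+\frac{9C^2t}{\log(1/s)}.
\end{equation}
When $s=0$ this means that $c=c'$. So the ray depends only on the number $\lim_\omega j_n/n$, and we obtain a family $(c_s)_{s\in\R}$. It is continuous by~\eqref{eq:modulus}. For $s\leq s'$, the choice of $i_n$ gives
$$d(c_s(t),c_{s'}(t'))=\lim_\omega d_n(\lfloor(s'-s)n\rfloor,t,t'),$$
so the family is invariant. Finally, \eqref{eq:lower} and~\eqref{eq:close} show that for $0<s\leq1$,
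$$d(c_0(t),c_s(t))\geq t/C-\log(1/s)-9C.$$
So the family is horocyclic, with $\kappa=1/(2C)$. Since $Z$ is a limit of the original space $Y$, Theorem~\ref{thm:family} is proved.\qed

\section{Invariant families in polyhedral spaces}\label{sec:families}

We now prove Proposition~\ref{pro:linear}. Let $(c_s)$ be an invariant family of rays in a polyhedral CAT(0) space of dimension $n$, and let
$$\Psi(s,t)=d(c_0(t),c_s(t))^2.$$
Inside a simplex, the family is an orbit of a Euclidean screw motion, as for the screw lines of von Neumann and Schoenberg~\cite{vNS}. We will show that only finitely many rotation speeds occur along the whole ray.

For each $t$, let $G_t$ be the set of parameters near which the carrier of $c_s(t)$ is a constant function of $s$. This set is open. It is also dense: in any open interval, a parameter at which the dimension of the carrier is maximal belongs to $G_t$, by (P2).

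\begin{lem}\label{lem:screw}
For each $t\geq0$, there are unique non-negative numbers $A(t)$ and $(A_\theta(t))_{\theta>0}$, with at most $n/2$ of the $A_\theta(t)$ non-zero, such that for all small $s$,
\begin{equation}\label{eq:screw}
\Psi(s,t)=A(t)s^2+\sum_{\theta>0}A_\theta(t)(2-2\cos\theta s).
\end{equation}
The function $A$ is constant. Each $A_\theta$ is of class $C^1$, and it satisfies $0\leq A_\theta''\leq2$ outside a closed discrete set.
\end{lem}

\begin{proof}
The germs at $0$ of the functions $s^2$ and $2-2\cos\theta s$ are linearly independent, which gives uniqueness.

Fix $t_0\geq0$. By Baire's theorem, there is $s_0$ which belongs to $G_{t_0}$ and to $G_t$ for every rational $t\geq0$. Let $\sigma_0$ be the carrier of $c_{s_0}(t_0)$. Let $t_1\geq0$ be a rational number close to $t_0$, on either side of it, and let $J$ be the closed interval between $t_0$ and $t_1$. By (P2), the carrier $\sigma$ of $c_{s_0}(t_1)$ contains $\sigma_0$. For $s$ close to $s_0$, both $c_s(t_0)$ and $c_s(t_1)$ lie in $\sigma$, so $c_s(J)$ is a straight segment of $\sigma$.

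For all small $\eps$, the points $c_s(t)$ with $|s-s_0|<\eps$ and $t\in J$ have the same affine span $V$. For small $s'$, the map $c_s(t)\mapsto c_{s+s'}(t)$ preserves distances, so it extends to a unique isometry $g_{s'}$ of $V$. These isometries depend continuously on $s'$, and they form a local one-parameter group. So for a suitable origin of $V$ we have $g_s(p)=e^{sR}p+sv$, where $R$ is skew-symmetric and $Rv=0$. Let $\Pi_\theta$ be the orthogonal projection onto $\ker(R^2+\theta^2)$. Then~\eqref{eq:screw} holds for small $s$, uniformly in $t\in J$, with
$$A(t)=|v|^2\qquad\text{and}\qquad A_\theta(t)=|\Pi_\theta c_{s_0}(t)|^2.$$
Thus, on each side of $t_0$, the function $A$ is constant and $A_\theta$ is a polynomial of degree at most $2$ with $0\leq A_\theta''\leq2$.

It remains to show that $A_\theta$ is differentiable at $t_0>0$. Let $\sigma_-$ and $\sigma_+$ be the simplices used on the two sides of $t_0$. For $s$ close to $s_0$, let $w_\pm(s)$ be the velocity of $c_s$ in $\sigma_\pm$. The point $c_s(t_0)$ is interior to $\sigma_0$. Let $\nu$ be a unit vector parallel to $\sigma_0$. Since $c_s$ is a geodesic, the triangle inequality for angles at $c_s(t_0)$ gives
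$$\angle(w_+(s),\nu)+\angle(-w_-(s),\nu)\geq\pi\quad\text{and}\quad\angle(w_+(s),-\nu)+\angle(-w_-(s),-\nu)\geq\pi.$$
These four angles are measured in $\sigma_+$ or in $\sigma_-$, and they add up to $2\pi$. So both inequalities are equalities, and $w_+(s)$ and $w_-(s)$ have the same component along $\sigma_0$. The one-sided derivatives of $\Psi(s,\cdot)$ at $t_0$ are
$$2\big\langle c_{s_0+s}(t_0)-c_{s_0}(t_0),\ w_\pm(s_0+s)-w_\pm(s_0)\big\rangle.$$
The first vector is parallel to $\sigma_0$, so the two derivatives agree for all small $s$. By linear independence again, the one-sided derivatives of each $A_\theta$ agree at $t_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:linear}]
By Lemma~\ref{lem:screw}, each $A_\theta$ is convex and non-negative on $[0,+\infty)$. If it does not vanish identically, then it is positive at $0$ or it is positive for all large $t$. Each possibility occurs for at most $n/2$ values of $\theta$, so only finitely many of the functions $A_\theta$ are non-zero. Each of them grows at most quadratically. Hence there is $C$ such that for all $t$,
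$$\lim_{s\to0}\frac{\Psi(s,t)}{s^2}=A+\sum_\theta\theta^2A_\theta(t)\leq C^2(1+t)^2.$$
By invariance and the triangle inequality, $d(c_0(t),c_s(t))\leq j\,d(c_0(t),c_{s/j}(t))$ for all $j\geq1$. Letting $j$ tend to infinity gives $d(c_0(t),c_s(t))\leq C(1+t)|s|$. For $s=e^{-\kappa t}$ this bound tends to $0$, so the family is not horocyclic.
\end{proof}

The proof of Theorem~\ref{thm:embedding} is now complete as well.

\section{Proof of the main consequences}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
A complex quasi-isometric to $X$ has the same rank as $X$. So the first condition implies the third one, by Theorem~\ref{thm:embedding} with $k=0$.

Haglund and Wise proved that every hyperbolic group is quasi-isometric to a uniformly locally finite CAT(0) cube complex (see~\cite[Theorem~1.8]{HaW}). Applying this to a uniform lattice of each rank one factor, and taking the product, we see that the third condition implies the second one. The second condition implies the first one by subdivision.
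\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Otherwise there are balls of $X$ with radii tending to infinity, which we may assume to have the same center $o$, and $L$-quasi-isometries $f_n$ from these balls to CAT(0) complexes $Y_n$ with $M$-bounded shapes. Then $Y=\lim_\omega(Y_n,f_n(o))$ is a CAT(0) space quasi-isometric to $X$. By Theorem~\ref{thm:family}, some limit $Z$ of $Y$ contains a horocyclic family. But $Z$ is an ultralimit of CAT(0) complexes with $M$-bounded shapes. This contradicts Lemma~\ref{lem:ultralimit} and Proposition~\ref{pro:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattices}]
The group $\Gamma$ is quasi-isometric to $X\times\mathcal{B}$, where $X$ is the symmetric space of the archimedean factors and $\mathcal{B}$ is the product of the Bruhat--Tits buildings of the other factors. The space $\mathcal{B}$ is a CAT(0) Euclidean complex with finitely many shapes. If every irreducible factor of $X$ has rank $1$, we replace $X$ by a finite-dimensional CAT(0) cube complex using Theorem~\ref{thm:classification}, and we obtain the required model.

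Otherwise, let $k$ be the dimension of $\mathcal{B}$. The space $X\times\mathcal{B}$ contains $X\times\R^k$, and it has rank $\rk X+k$ by Theorem~\ref{thm:kleiner}. By Theorem~\ref{thm:embedding}, it is not quasi-isometric to a CAT(0) complex with bounded shapes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBP} S.~Bader, O.~Bensaid and H.~Petyt. From branching quasiflats to flats in CAT(0) cube complexes. arXiv:2605.10248, 2026.

\bibitem{Bri} M.~R. Bridson. On the semisimplicity of polyhedral isometries. \emph{Proc. Amer. Math. Soc.}, 127:2143--2146, 1999.

\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem{CDM} R.~Charney, M.~Davis and G.~Moussong. Nonpositively curved, piecewise Euclidean structures on hyperbolic manifolds. \emph{Michigan Math. J.}, 44:201--208, 1997.

\bibitem{DOZ} M.~W. Davis, B.~Okun and F.~Zheng. Piecewise Euclidean structures and Eberlein's Rigidity Theorem in the singular case. \emph{Geom. Topol.}, 3:303--330, 1999.

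\bibitem{FW} D.~Fisher and K.~Whyte. Quasi-isometric embeddings of symmetric spaces. \emph{Geom. Topol.}, 22:3049--3082, 2018.

\bibitem{Hae} T.~Haettel. Higher rank lattices are not coarse median. \emph{Algebr. Geom. Topol.}, 16:2895--2910, 2016.

\bibitem{HaW} F.~Haglund and D.~T. Wise. A combination theorem for special cube complexes. \emph{Ann. of Math. (2)}, 176:1427--1482, 2012.

\bibitem{HKS} J.~Huang, B.~Kleiner and S.~Stadler. Morse quasiflats II. arXiv:2003.08912, 2020.

\bibitem{HW} W.~Hurewicz and H.~Wallman. \emph{Dimension theory}. Princeton University Press, 1941.

\bibitem{Kin} J.~F.~C. Kingman. The ergodic theory of subadditive stochastic processes. \emph{J. Roy. Statist. Soc. Ser. B}, 30:499--510, 1968.

\bibitem{Kle} B.~Kleiner. The local structure of length spaces with curvature bounded above. \emph{Math. Z.}, 231:409--456, 1999.

\bibitem{KLa} B.~Kleiner and U.~Lang. Higher rank hyperbolicity. \emph{Invent. Math.}, 221:597--664, 2020.

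\bibitem{KL} B.~Kleiner and B.~Leeb. Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings. \emph{Publ. Math. IH\'ES}, 86:115--197, 1997.

\bibitem{LS} U.~Lang and V.~Schroeder. Quasiflats in Hadamard spaces. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 30:339--352, 1997.

\bibitem{Leeb} B.~Leeb. A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry. \emph{Bonner Math. Schriften}, 326, 2000. arXiv:0903.0584.

\bibitem{MP} Z.~Munro and H.~Petyt. Coarse obstructions to cocompact cubulation. arXiv:2407.09275, 2024.

\bibitem{vNS} J.~von Neumann and I.~J. Schoenberg. Fourier integrals and metric geometry. \emph{Trans. Amer. Math. Soc.}, 50:226--251, 1941.

\bibitem{Sha} Y.~Shalom. Harmonic analysis, cohomology, and the large-scale geometry of amenable groups. \emph{Acta Math.}, 192:119--185, 2004.

\end{thebibliography}

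\end{document}
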